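\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tM}{\widetilde{M}}
\allowdisplaybreaks

\title[Entry times distribution for horocycle flows]
{Entry times distribution for horocycle flows and the spacing of closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the horocycle flow of almost every smooth negatively curved metric on a
closed surface obeys the Poisson law: its entry times to a shrinking ball about a typical
point converge to a Poisson process. These flows have zero entropy and lie outside the
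reach of the mixing conditions from which such laws are usually derived. The same argument
shows that for almost every such metric the lengths of the closed geodesics have Poisson
statistics on the scale of their exponentially small mean spacing.
\end{abstract}

\maketitle

\section{Introduction}

The basic question about the visits of an orbit to a small set is which deterministic
systems make them look like independent rare events. Pitskel~\cite{Pit} obtained the
Poisson law for Markov chains and hyperbolic toral maps. For metric balls the Poisson or
exponential law is now known for many non-uniformly hyperbolic and conformal
systems~\cite{CC,PS,PUZ}, for systems that are exponentially mixing of all
orders~\cite{DFL}, and for certain products with a chaotic factor~\cite{Au}. Haydn and
Yang~\cite{HY} proved it for Bowen balls of $\phi$-mixing measures by the Chen--Stein
method. In all these results successive visits are independent because the system forgets
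its state quickly.

Much less is known when it does not. Circle rotations have non-Poissonian
statistics~\cite{CF}, while a symbolic process of zero entropy with exponential return
times was constructed by Grzegorek and Kupsa~\cite{GK}. The natural test case is the
horocycle flow, the standard example of a parabolic system. For it one knows logarithm
laws~\cite{AM} and, for entries to a cusp, a limit law which is not
exponential~\cite{MP}. To our knowledge no limit law for the entries to small balls has
been proved for any horocycle flow.

The geodesic flow converts this into a spacing problem. One has about $1/r$ geodesics with
lengths in a unit interval, and asks how many of the lengths fall in a window of size $r$.
The best known problem of this type concerns the closed geodesics. In the absence of
arithmetic degeneracies, the periods of a chaotic flow are expected to be Poissonian on
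the scale of their mean spacing (see~\cite{HS} for numerical evidence). The rigorous
results we know of concern the smallest gaps~\cite{DJ,Sch}, or geodesics of bounded length
on surfaces of large genus~\cite{MiP}.

Here we solve both problems for almost every smooth metric on a surface. The idea of
attacking a spacing problem with infinitely many random parameters is due to
Sinai~\cite{Si} and Major~\cite{Maj}, who counted lattice points near a rough random
curve. Moving a length by a local change of the metric is also a familiar device
(see~\cite{DJ,Sch}). The difficulty is that there are exponentially many geodesics of
length $T$, whereas a $C^\infty$ perturbation has only subexponentially many parameters
large enough to matter. The lengths are therefore far from independent. However, a
Chen--Stein argument only has to move one length while freezing most of the others, and we
show that bumps of radius $T^{-D}$ suffice for this.

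The results are stated in Section~\ref{s.results}. Section~\ref{s.rec} shows that most long
geodesics can be told apart at polynomial resolution. In Section~\ref{s.stein} we deduce a
general Poisson approximation for families of geodesics. It is applied to horocycle flows
in Section~\ref{s.horo} and to closed geodesics in Section~\ref{s.closed}.

\section{Main results}\label{s.results}

Let $M$ be a closed connected manifold with a $C^\infty$ metric $g_0$ of negative sectional
curvature and distance $d_0$. Fix a smooth $\chi:[0,\infty)\to[0,1]$ which equals $1$ on
$[0,2]$ and $0$ on $[3,\infty)$. For every $k\ge1$ for which $3\cdot2^{-k}$ is less than
the injectivity radius, let $P_k\subset M$ be a maximal $2^{-k}$-separated set. A
\emph{bump of level $k$} is a pair $b=(k,p)$ with $p\in P_k$, and we put
$\varphi_b=\chi(2^kd_0(p,\cdot))$. Let the $\theta_b$ be independent and uniform in
$[-ae^{-k^2},ae^{-k^2}]$, and set
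$$
g_\theta=\exp\Big(2\sum_b\theta_b\varphi_b\Big)g_0 .
$$
The supports on one level overlap boundedly, so every $C^m$-norm of the exponent is $O(a)$,
uniformly in $\theta$. We fix $a>0$ so small that the curvatures of all $g_\theta$ lie
between two negative constants. \emph{Almost every metric} means $g_\theta$ for almost
every $\theta$. Since $g_0$ is arbitrary and $a$ is as small as we like, a property of
almost every metric is in particular $C^\infty$-dense among negatively curved metrics. We
write $h=h(g)$ for the topological entropy of the geodesic flow $G_s$ on the unit tangent
bundle $SM$.

Suppose that $M$ is an oriented surface. A unit vector of the universal cover $\tM$ is a
pair $(z,\xi)$, where $z$ is its base point and $\xi\in\partial\tM$ is the point to which it
points. The \emph{horocycle flow} $H_\tau$ keeps $\xi$ fixed and moves $z$ with unit speed
along the horocycle centred at $\xi$. On $SM$ it has zero entropy and a unique invariant
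probability measure $\mu$~\cite{Mar}. Let $\cB_r(y)\subset SM$ be the open ball in the
Sasaki metric. The \emph{entry times} $0<\tau_r^1(x)<\tau_r^2(x)<\cdots$ are the positive
left endpoints of the components of $\{\tau:H_\tau x\in\cB_r(y)\}$. Let $\lambda_r$ be the
$\mu$-expected number of entries per unit time.

\begin{thm}\label{t.horo}
Let $M$ be an oriented surface. For almost every metric and $\mu$-almost every $y$ the
following holds. If $x$ has a law $\mathbb{P}\ll\mu$, then the point process
$\{\lambda_r\tau^j_r(x)\}_{j\ge1}$ converges in distribution, as $r\to0$, to the Poisson
process of intensity one. In particular, for all $t>0$ and $k\ge0$,
$$
\lim_{r\to0}\mathbb{P}\big(\#\{j:\tau^j_r\le t/\lambda_r\}=k\big)=e^{-t}\frac{t^k}{k!}.
$$
\end{thm}

The metric is fixed in this statement, and the only randomness is in the initial point.

Now let $M$ have any dimension. Let $\ell_1\le\ell_2\le\cdots$ be the lengths of the
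unoriented primitive closed geodesics and put $N(R)=\frac12\mathrm{li}(e^{hR})$. The
estimate
\begin{equation}\label{e.pgt}
\#\{j:\ell_j\le R\}=N(R)+O(e^{(h-\epsilon)R})\quad\text{for some }\epsilon>0
\end{equation}
holds for every negatively curved closed surface~\cite{PoS}, and in higher dimension for
metrics sufficiently close to constant curvature~\cite{GLP}. The numbers $e_j=N(\ell_j)$
have mean spacing one.

\begin{thm}\label{t.closed}
For almost every metric which satisfies~\eqref{e.pgt}, and hence for almost every metric on
a surface, the following holds. If $t$ is uniform in $[0,X]$, then the point process
$\{e_j-t\}_j$ converges in distribution, as $X\to\infty$, to the Poisson process of
intensity one. Moreover, for all $u>0$,
$$
\lim_{n\to\infty}\frac1n\#\{j\le n:e_{j+1}-e_j>u\}=e^{-u}.
$$
\end{thm}

Some metrics must be excluded in Theorem~\ref{t.closed}, since arithmetic surfaces have
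exponentially large multiplicities. Our method says nothing about a prescribed metric. In
particular we do not decide whether Theorem~\ref{t.horo} holds in constant curvature.

\section{Recurrence of long geodesics}\label{s.rec}

Let $\Gamma$ be the deck group of $\tM$, let $\Omega$ be a bounded Borel fundamental domain,
let $o\in\Omega$, and put $|\gamma|=d(o,\gamma o)$. In this section and the next, $C$ and $c$
are positive constants that do not depend on $\theta$ or on the large integer $T$. We use
the standard geometry of negative curvature~\cite{BH} and the bound
\begin{equation}\label{e.count}
\#\{\gamma\in\Gamma:|\gamma|\le R\}\le Ce^{hR}
\end{equation}
(see~\cite{Co}). Its constant is uniform because the metrics are uniformly pinched and
bi-Lipschitz, so that the counting function is supermultiplicative up to a uniform factor.
We also use a consequence of Gronwall's inequality. If two points $\omega(t)$ and
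$\omega(t+\lambda)$, $0<\lambda\le1$, of a unit speed geodesic lie within $\delta$ of a
geodesic line $\omega'$, then $\omega'$ has a unit speed parametrisation with
\begin{equation}\label{e.gronwall}
d(\omega(t+u),\omega'(t+u))\le C\delta\lambda^{-1}e^{C|u|}\qquad(u\in\R).
\end{equation}

Fix $C_0\ge1$. We let $\cG$ be one of the following two collections of geodesics in $M$:
\begin{itemize}
\item[(C)] the unoriented primitive closed geodesics;
\item[(S)] the projections of the segments $[z,\gamma o]$, $\gamma\in\Gamma$, for a given
$z\in\Omega$ with $d_0(z,\Gamma o)\ge1/C_0$.
\end{itemize}
The members of $\cG$ carry topological labels $i$, so the geodesic $\omega_i$ and its length
$\ell_i$ are defined for all our metrics at once. Put
$\cG_T=\{i:T/C_0\le\ell_i\le C_0T\}$.

\begin{thm}\label{t.rec}
For all $C_0,q\ge1$ there is $D$ such that the following holds for all large $T$, uniformly
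in $\theta$ and $z$.\\
(i) There is a set $\cR\subset\cG_T$ with
$\#\{i\in\cR:\ell_i\le R\}\le T^{-q}e^{hR}$ for all $R$, such that for distinct
$i,j\in\cG_T\setminus\cR$ the geodesic $\omega_i$ is not contained in the
$T^{-D}$-neighbourhood of $\omega_j$.\\
(ii) The $T^{-D}$-neighbourhood of a union of at most $T^q$ geodesic arcs of length at most
one contains at most $e^{T/2}$ members of $\cG_T$.
\end{thm}

Both parts rest on the following lemma.

\begin{lemma}\label{l.shadow}
Let $\omega$ be a geodesic in $\tM$ which projects into the $\delta$-neighbourhood,
$\delta\le1$, of $m$ geodesic arcs of length at most one. For each interval $J=[t,t+1]$ in
its domain, some lift of one of the arcs passes within $\delta$ of two points of $\omega(J)$
that are at least $c/m$ apart. The line $\omega'$ containing this lift can be parametrised
so that $d(\omega(t+u),\omega'(t+u))\le C\delta me^{C|u|}$.
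\end{lemma}

\begin{proof}
At most $Cm$ lifts come within distance one of $\omega(J)$. The $\delta$-neighbourhood of
one of them therefore covers a subset of $\omega(J)$ of measure at least $c/m$. Now
apply~\eqref{e.gronwall}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.rec}]
We count geodesics by the following coding. Cut a lift (one period of it in case (C)) into
pieces, and choose points $\gamma_0o,\gamma_1o,\dots,\gamma_no$ within bounded distance of
the cut points. In case (S) take $\gamma_0=e$ and $\gamma_n=\gamma$. In case (C) let
$\gamma_n\gamma_0^{-1}$ be the translation by one period. The \emph{increments}
$\gamma_{k-1}^{-1}\gamma_k$ determine the geodesic. By~\eqref{e.count} a piece of length
$\lambda$ has at most $Ce^{h\lambda}$ possible increments.

(ii) Let $\delta=T^{-D}$ and $m=T^q$. Cut into pieces of length
$L'=c\log(1/\delta m)$ and one shorter piece. By Lemma~\ref{l.shadow}, each full piece is,
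modulo $\Gamma$, within bounded distance of one of $2m$ segments, obtained by prolonging the
arcs in either direction. So it has at most $Cm$ possible increments. The total number is at
most $Ce^{hL'}(Cm)^{C_0T/L'}$, which is less than $e^{T/2}$ for large $T$ if $D$ is large.

(i) Put $L=D_0\log T$ and $\rho=e^{-L}$, with $D_0\ge2$ to be chosen. Let $\cR$ consist of
the members of $\cG_T$ with one of these properties:
\begin{itemize}
\item[(a)] two distinct lifts run within $\rho$ of each other for time $L$, in the same or
in opposite directions;
\item[(b)] we are in case (S), and a lift passes within $\rho$ of a point of
$\Gamma o\cup\Gamma z$ other than its endpoints.
\end{itemize}
We claim that each member of $\cR$ can be cut into at most five pieces, in such a way that
the increment of one piece of length at least $cL$ is determined by that of another piece
up to a bounded number of choices. Summing over the integer parts of the lengths of the
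pieces then gives $\#\{i\in\cR:\ell_i\le R\}\le CT^5e^{h(R-cL)}$. This is the required bound
if $D_0$ is large.

In case (a) there are a lift $\omega$, an element $\alpha\ne e$ of $\Gamma$ and a number $v$
with $d(\alpha\omega(t),\omega(v\pm t))\le\rho$ for $t$ in an interval of length $L$. For a
closed geodesic and the plus sign we may assume $|v|\le\ell_i/2$. For the minus sign, half
of the interval is disjoint from its image under $t\mapsto v-t$. For the plus sign we have
$|v|\ge c$, because $\alpha$ moves every point by at least the systole. If $|v|<L/4$, choose
$n$ with $L/4\le n|v|\le L/2$. Then $d(\alpha^n\omega(t),\omega(nv+t))\le n\rho\le1$ on an
interval of length $L/2$. So in all cases there are two non-overlapping pieces of length
$L/4$ that stay within distance one of each other modulo $\Gamma$. Their increments agree up
to inversion and bounded factors on either side.

In case (b) let $\omega(t)$ be within $\rho$ of the point $p$ in question. The set
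$\Gamma o\cup\Gamma z$ is $c$-separated, so $t$ and $\ell_i-t$ are bounded below. Suppose
$t\le\ell_i/2$. The increment of $\omega[0,t]$ determines $p$ up to boundedly many choices.
By convexity and~\eqref{e.gronwall}, $\omega[t,t+cL]$ stays within distance one of the line
through $z$ and $p$, and this determines its increment up to boundedly many choices. If
$t>\ell_i/2$ we argue from the other end. This proves the claim.

Now let $i,j\in\cG_T\setminus\cR$, and suppose that $\omega_i$ lies in the
$T^{-D}$-neighbourhood of $\omega_j$. Let $\omega$ be a lift of $\omega_i$. For a unit
interval $J$ in its domain, let $J^+$ be the $(L+1)$-neighbourhood of $J$ in that domain. If
$D$ is large, Lemma~\ref{l.shadow} with $m\le C_0T+1$ gives a lift $\omega^J$ of $\omega_j$
whose line stays within $\rho/2$ of $\omega$ on $J^+$.

In case (C), adjacent intervals $J$ give the same lift, because $j$ does not satisfy (a).
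This lift stays at bounded distance from $\omega$, so the two lines coincide and $i=j$.

In case (S), an endpoint of $\omega^J$ with parameter in $J^+$ must be an endpoint of
$\omega$, because $i$ does not satisfy (b). Its parameter is then within $\rho$ of $0$ or
$\ell_i$. Also $\omega^J$ follows $\omega(J)$ for a time at least $c/T\gg\rho$. Hence the
parameter interval of the segment $\omega^J$ contains $J^+\cap(\rho,\ell_i-\rho)$. As
before, all the $\omega^J$ are therefore equal. This segment passes within $\rho$ of both
endpoints of $\omega$. Since $j$ does not satisfy (b), they are its own endpoints. As
$z\notin\Gamma o$, it follows that $i=j$.
\end{proof}

\section{Random metrics have locally Poisson distributed lengths}\label{s.stein}

Let $\cI\subset\cG$, and let $f_i:\R\to[0,1]$, $i\in\cI$, be Borel functions supported in
$[-C_0,C_0]$. Put $\Delta=e^{-\sqrt T}$ and
$$
F_i(s)=f_i\big(e^T(\ell_i-s)\big),\qquad
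\bar F_i(s)=\frac1\Delta\int_0^\Delta F_i(s+v)\,dv,
$$
\begin{equation}\label{e.Phi}
\Phi(s)=\prod_{i\in\cI}(1-F_i(s))-\prod_{i\in\cI}(1-\bar F_i(s)).
\end{equation}
The first product tests the lengths near $s$ on the scale $e^{-T}$. Since
$\bar F_i\le2C_0e^{-T}/\Delta$, the second satisfies
\begin{equation}\label{e.exp}
\prod_i(1-\bar F_i(s))=\exp\Big(-\sum_i\bar F_i(s)\Big)+o(1)
\end{equation}
uniformly. This is the generating functional of a Poisson process whose intensity is found
by counting on the much larger scale $\Delta$. We shall show that $\Phi$ has small averages
over the \emph{grid intervals} $I=[kT^{-2},(k+1)T^{-2}]$. We write
$\langle\Phi\rangle_I=T^2\int_I\Phi(s)\,ds$.

\begin{thm}\label{t.core}
Let $C_0,q\ge1$, let $T$ be large and put $\eta=\exp(-T^{1/4})$. The space of parameters
$\theta$ has a measurable partition into \emph{cells}, each with a reference metric $g_*$,
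with the following properties.\\
(i) In a cell, the length of any curve equals its $g_*$-length up to a factor
$e^{\pm C\eta}$.\\
(ii) Fix a cell, and let $\cG_T$ and $\cR$ be the sets of Theorem~\ref{t.rec} for $g_*$.
For every $\cI\subset\cG_T$ with $\#\cI\le T^{C_0}e^T$, all functions $f_i$ as above and
every grid interval $I$,
$$
\E\big(|\langle\Phi\rangle_I|\;\big|\;\mathrm{cell}\big)
\le T^{-q}+CT^2e^{-T}\#(\cI\cap\cR).
$$
\end{thm}

Note that (i) gives $h=h(g_*)+O(\eta)$ in a cell. The proof uses a form of the Chen--Stein
bound of~\cite{AGG} which compares two families of rare events.

\begin{lemma}\label{l.stein}
Let $X_i,Y_i$ be finitely many random variables with values in $[0,1]$. Suppose that for
each $i$ there are a set of indices $D_i\ni i$ and a $\sigma$-algebra $\mathcal{A}_i$ such
that $X_j$ and $Y_j$ are $\mathcal{A}_i$-measurable for all $j\notin D_i$. Then
$$
\Big|\E\prod_i(1-X_i)-\E\prod_i(1-Y_i)\Big|\le R_1+R_2,
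$$
where
$$
R_1=\sum_i\E\big|\E(X_i-Y_i\mid\mathcal{A}_i)\big|,\qquad
R_2=\sum_i\sum_{j\in D_i\setminus\{i\}}\E\big((X_i+Y_i)(X_j+Y_j)\big).
$$
\end{lemma}

\begin{proof}
For $0\le t\le1$ put $Z_j=1-tX_j-(1-t)Y_j\in[0,1]$. Then
$\frac{d}{dt}\prod_jZ_j=\sum_i(Y_i-X_i)\prod_{j\ne i}Z_j$. The product in the $i$th term
differs by at most $\sum_{j\in D_i\setminus\{i\}}(X_j+Y_j)$ from $\prod_{j\notin D_i}Z_j$,
which is $\mathcal{A}_i$-measurable and lies in $[0,1]$. Take expectations and integrate
over $t$.
\end{proof}

We also need to know that geodesics move little when the metric does.

\begin{lemma}\label{l.stable}
Suppose that the lengths of curves in two of our metrics $g,g'$ agree up to a factor
$e^{\pm\epsilon}$. Let $i\in\cG$ have $g$-length $\ell\ge1$, with $\epsilon\ell$ small. Then
the two geodesics with label $i$ have constant speed parametrisations on $[0,1]$ which are
within $C\ell\epsilon^{1/3}$ of each other.
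\end{lemma}

\begin{proof}
Let $\omega,\omega'$ be the two geodesics from $p$ to $p'$ in $\tM$. We have
$d(p,\omega'(t))\le e^{2\epsilon}t\ell$ and $d(p',\omega'(t))\le e^{2\epsilon}(1-t)\ell$. The
CAT(0) inequality for $g$ gives
$$
d(\omega(t),\omega'(t))^2\le(1-t)d(p,\omega'(t))^2+t\,d(p',\omega'(t))^2-t(1-t)\ell^2
\le C\epsilon\ell^2 .
$$
For a closed geodesic let $\omega,\omega'$ be the two axes. At distance $u$ from $\omega$,
the nearest point projection to $\omega$ contracts by the factor $1/\cosh(cu)$. A period of
$\omega'$ has $g$-length at most $e^{2\epsilon}\ell$, and its projection has length at least
$\ell$. So the integral of $1-1/\cosh(cu)$ over this period is at most $C\epsilon\ell$. As
$u$ is $1$-Lipschitz, $u\le C(\epsilon\ell)^{1/3}$ everywhere on $\omega'$. Now apply the
first case to one period of $\omega'$ and use the convexity of the distance.
\end{proof}

\subsection{Poisson approximation}

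\begin{proof}[Proof of Theorem~\ref{t.core}]
Let $D_1$ be the exponent of Theorem~\ref{t.rec}, and let $D_2>D_1$ be chosen below. Take
two levels $k_1<k_2$ such that $\delta_l=2^{-k_l}$ is within a factor two of $T^{-D_l-1}$.
On these levels the range of $\theta_b$ has length at least $\exp(-C\log^2T)$. Cut it into
equal intervals of length between $\eta$ and $2\eta$. A cell is given by one such interval
for each bump of level $k_1$ or $k_2$, together with the exact values of all other
$\theta_b$. Its centre is $g_*$. Then (i) is clear. From now on $\E$ is the expectation in a
fixed cell, where the free coordinates are independent and uniform. A star refers to $g_*$.

Say that $b=(k_l,p)$ \emph{touches} $i$ if $d_0(p,\omega_i^*)\le4\delta_l$, and that it
\emph{sits on} $i$ if $d_0(p,\omega_i^*)\le\delta_l$. Every point of $\omega_i^*$ is within
$\delta_l$ of the centre of a bump of level $k_l$ that sits on $i$. The first variation
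formula reads
$$
\frac{\partial\ell_i}{\partial\theta_b}=\int_{\omega_i}\varphi_b\,ds .
$$
By Lemma~\ref{l.stable} the geodesics move by at most $CT\eta^{1/3}$ within the cell. Hence,
throughout the cell:
\begin{itemize}
\item if $b$ does not touch $i$, then $\ell_i$ does not depend on $\theta_b$;
\item if $b$ sits on $i$, then $\partial\ell_i/\partial\theta_b$ is at least $c\delta_l$ and
is constant up to a factor $1+O(\eta^{1/4})$.
\end{itemize}

Removing one index from $\cI$ changes $\langle\Phi\rangle_I$ by at most $CT^2e^{-T}$. We may
therefore assume $\cI\cap\cR=\varnothing$. By Theorem~\ref{t.rec}(i), for distinct
$i,j\in\cI$ some bump of level $k_1$ sits on $i$ and does not touch $j$. Integrate first
over its coordinate, and then over that of a bump of level $k_1$ which sits on $j$. For
Borel functions $\phi,\phi'\ge0$ this gives
\begin{equation}\label{e.density}
\E\phi(\ell_i)\le\frac{C}{\eta\delta_1}\int\phi,\qquad
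\E\big(\phi(\ell_i)\phi'(\ell_j)\big)\le\frac{C}{(\eta\delta_1)^2}\int\phi\int\phi' .
\end{equation}
As functions of $\ell_i$, both $F_i(s)$ and $\bar F_i(s)$ are supported within $2\Delta$ of
$s$. They have the same integral, which is at most $2C_0e^{-T}$.

In the cell $|\ell_i-\ell_i^*|\le\sigma:=CT\eta$. So only the indices in
$\cI(s)=\{i\in\cI:|\ell_i^*-s|\le2\sigma\}$ contribute to $\Phi(s)$. Put
$n=8\sigma T^{C_0+2+3q}e^T$. By Markov's inequality $\#\cI(s)\le n/2$ outside a fraction
$T^{-3q}$ of the points $s\in I$. We shall show that
\begin{equation}\label{e.cov}
\E\big(\Phi(s)\Phi(s')\big)=O(T^{-3q})
\end{equation}
whenever $\#\cI(s),\#\cI(s')\le n/2$ and $|s-s'|>4\sigma$. Since $|\Phi|\le1$, it follows
that $\E\langle\Phi\rangle_I^2=O(T^{-3q})$, which proves (ii).

Fix such $s,s'$, and let $\cJ$ be the disjoint union of $\cI(s)$ and $\cI(s')$. Note that
\begin{equation}\label{e.Q}
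\frac{ne^{-T}}{\eta\delta_1}\le T^Q,\qquad Q=C_0+3q+D_1+5,
\end{equation}
and that $Q$ does not depend on $D_2$.

\medskip
\noindent\textbf{Choice of a bump for each geodesic:}
Put $\epsilon=T^{-2Q-3q}$. Call a bump of level $k_2$ \emph{crowded} if it touches more than
$\epsilon n$ members of $\cJ$. If we draw $\lceil T/\epsilon\rceil$ members of $\cJ$
independently and uniformly, a given crowded bump touches none of them with probability at
most $e^{-T}$. There are only polynomially many bumps of level $k_2$. So there is a set of
at most $\lceil T/\epsilon\rceil$ members of $\cJ$ such that every crowded bump touches one
of them.

If all bumps of level $k_2$ that sit on $i$ are crowded, then $\omega_i^*$ lies within
$C\delta_2$ of these geodesics, which consist of at most $T^{2Q+3q+3}$ arcs of length at
most one. We choose $D_2$ by Theorem~\ref{t.rec}(ii), so that there are at most $e^{T/2}$
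such $i$. By~\eqref{e.density}, deleting them changes the left side of~\eqref{e.cov} by at
most $Ce^{-T/2}/(\eta\delta_1)$, which is negligible. For each remaining $i$ choose a bump
$b(i)$ of level $k_2$ which sits on $i$ and is not crowded.

Let $D_i$ be the set of remaining members of $\cJ$ touched by $b(i)$, and let
$\mathcal{A}_i$ be generated by all coordinates except $\theta_{b(i)}$. We apply
Lemma~\ref{l.stein} twice, with $X_i=F_i(s)$ and $Y_i=\bar F_i(s)$ for $i\in\cI(s)$. For
$i\in\cI(s')$ we take $X_i=Y_i=F_i(s')$ the first time and $X_i=Y_i=\bar F_i(s')$ the second
time. To obtain~\eqref{e.cov} it remains to bound $R_1$ and $R_2$.

\medskip
\noindent\textbf{Estimate of $R_1$:}
Let $i\in\cI(s)$. Given $\mathcal{A}_i$, the length $\ell_i$ ranges over an interval
$[u,u']$ with $u'-u\ge c\eta\delta_2$, and has density $(1+O(\eta^{1/4}))/(u'-u)$ there. As
a function of $\ell_i$, the difference $X_i-Y_i$ has integral zero. Therefore
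$$
|\E(X_i-Y_i\mid\mathcal{A}_i)|\le\frac{Ce^{-T}}{\eta\delta_2}
\Big(\eta^{1/4}+\mathbf{1}_{|u-s|\le2\Delta}+\mathbf{1}_{|u'-s|\le2\Delta}\Big).
$$
Both $u$ and $u'$ increase at rate at least $c\delta_1$ in the coordinate of a bump of level
$k_1$ that sits on $i$. So each indicator has expectation at most $C\Delta/(\eta\delta_1)$.
By~\eqref{e.Q},
$$
R_1\le CT^Q\delta_2^{-1}\Big(\eta^{1/4}+\frac{\Delta}{\eta\delta_1}\Big),
$$
which tends to zero faster than any power of $T$.

\medskip
\noindent\textbf{Estimate of $R_2$:}
There are at most $\epsilon n^2$ terms. By~\eqref{e.density} and~\eqref{e.Q},
$$
R_2\le C\epsilon n^2\Big(\frac{e^{-T}}{\eta\delta_1}\Big)^2\le CT^{-3q}.
$$
This proves~\eqref{e.cov} and the theorem.
\end{proof}

In the applications we take $q=12$. We let $\cF$ be the countable set of compactly
supported, continuous, piecewise linear functions $\R\to[0,1]$ with rational vertices.

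\section{Poisson distributed entry times for horocycle flows}\label{s.horo}

Here $M$ is an oriented surface. We first recall what we need about a single metric. In
these facts, and in Lemma~\ref{l.meso}, the constants may depend on the metric. Let
$\beta_\xi(z,z')=\lim_{p\to\xi}(d(z,p)-d(z',p))$.

\begin{itemize}
\item[(H1)] The Patterson--Sullivan measures $\nu_z$ on $\partial\tM$ are equivariant and
satisfy $d\nu_{z'}/d\nu_z(\xi)=e^{h\beta_\xi(z,z')}$. The set of $\xi$ for which the ray
$[z,\xi)$ meets a ball of fixed radius about $p$ has $\nu_z$-measure $\asymp e^{-hd(z,p)}$
(see~\cite{Co,PPS}). For fixed $\xi$ the horocycle flow preserves area and $\beta_\xi$, so
after normalisation $d\mu=dz\,d\nu_z(\xi)$.
\item[(H2)] The horocycles carry the Margulis measures $m^s$, which vary continuously and
are multiplied by $e^{-ht}$ under $G_t$. The measure of maximal entropy $m$ is locally the
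product of $m^s$ and a measure on weak unstable leaves, up to a H\"older density. These leaf
measures give mass between $c\epsilon^C$ and $C\epsilon^c$ to balls of radius
$\epsilon\le1$ (see~\cite{Mg,PPS}). In particular a horocyclic arc of length $V\ge1$ is
contracted to length $\asymp1$ at time $h^{-1}\log V$. The stable and unstable foliations,
and the vector field of $H$, are $C^1$~\cite{HP}.
\item[(H3)] By Dolgopyat's theorem~\cite{Do}, for Lipschitz $\phi,\phi'$,
$$
\Big|\int(\phi\circ G_t)\,\phi'\,dm-m(\phi)m(\phi')\Big|
\le Ce^{-c|t|}\|\phi\|_{\rm Lip}\|\phi'\|_{\rm Lip}.
$$
\end{itemize}

Lift $y$ to $(z,\zeta)$ and $x$ to $(z',\xi)$ with $z,z'\in\Omega$. We parametrise
$\partial\tM$ by the angle $\psi$ at $z$, measured from $\zeta$. For small $r$ put
$$
T=\lceil\log(1/r)\rceil,\qquad U=\frac1{r\,\nu_z([-r,r])},\qquad
\nu^r(J)=\frac{\nu_z(rJ)}{\nu_z([-r,r])}.
$$
Let $T_2\asymp T$ be the time at which the normal Jacobi field along $[z,\zeta)$ with
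initial data $(0,1)$ reaches the size $1/r$. By bounded distortion, in any range
$|\psi|\le Cr$ the circle of radius $T_2$ about $z$ has length element $\asymp d\psi/r$. So
by (H1), $\nu_z(rJ)\asymp e^{-hT_2}$ and $\nu^r(J)\asymp1$ for every fixed bounded interval
$J$. Consequently
\begin{equation}\label{e.T1}
T_1:=h^{-1}\log U=T_2+T/h+O(1).
\end{equation}

For $\gamma\in\Gamma$ let $\psi_\gamma$ be the angle of $\gamma\xi$, and define
$\tau_\gamma,t_\gamma$ by $H_{\tau_\gamma}(\gamma x)=G_{t_\gamma}(z,\gamma\xi)$. Thus
$t_\gamma=\beta_{\gamma\xi}(z,\gamma z')$. The points
$$
X_\gamma(x)=(\tau_\gamma/U,\ \psi_\gamma/r,\ t_\gamma/r)\in\R^3
$$
record when and where the orbit of $x$ crosses a transversal through $y$ with coordinates
$(\psi,t)$. In the flow box over this transversal
\begin{equation}\label{e.flux}
d\mu=e^{ht}\,d\tau\,d\nu_z(\psi)\,dt .
\end{equation}
Replacing $x$ by $G_{-s}x$ lowers $t_\gamma$ by $s$, fixes $\psi_\gamma$, and multiplies
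$\tau_\gamma$ by $e^{O(s)}$. For a continuous $f:\R^3\to[0,1]$ with compact support put
$$
\Pi_f(x)=\prod_\gamma\big(1-f(X_\gamma(x))\big),\qquad
\Lambda_r(f)=\int f\,d\tau\,d\nu^r\,dt .
$$
Theorem~\ref{t.horo} will follow from a more precise statement, in which we average only
over a short geodesic segment through $x$.

\begin{thm}\label{t.marked}
For almost every metric, for $\mu\times\mu$-almost every $(x,y)$ and for every such $f$,
$$
\lim_{r\to0}\Big(T\int_0^{1/T}\Pi_f(G_{-s}x)\,ds-e^{-\Lambda_r(f)}\Big)=0 .
$$
\end{thm}

The first lemma counts crossings on the scale $\Delta=e^{-\sqrt T}$. It holds for every
metric and every $y$.

\begin{lemma}\label{l.meso}
As $r\to0$, uniformly in $x$,
$$
\frac1\Delta\int_0^\Delta\sum_\gamma f(X_\gamma(G_{-v}x))\,dv=\Lambda_r(f)+o(1).
$$
\end{lemma}

\begin{proof}
For a horocyclic arc $W$ of length $V\ge1$ and a Lipschitz function $\phi$ we have
\begin{equation}\label{e.equi}
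\frac1{m^s(W)}\int_W\phi\,dm^s=m(\phi)+O(V^{-c}\|\phi\|_{\rm Lip}).
\end{equation}
This is Margulis' thickening argument. Write $W=G_{-t}W'$, where $W'$ has a small fixed
length and $t=h^{-1}\log V+O(1)$. In product coordinates near $W'$, let $\phi'$ be the
indicator of $W'$, smoothed on the scale $\epsilon$, times a bump of radius $\epsilon$ and
mass one in the weak unstable coordinate. By (H2),
$\|\phi'\|_{\rm Lip}\le C\epsilon^{-C}$. Since $G_{-t}$ does not expand weak unstable leaves
by more than a constant,
$$
\int(\phi\circ G_{-t})\,\phi'\,dm=\int_{W'}\phi\circ G_{-t}\,dm^s
+O(\epsilon^c\|\phi\|_{\rm Lip}).
$$
Now (H3), with $\epsilon$ a small negative power of $V$, gives~\eqref{e.equi}.

Fix bounded intervals $J_1,J_2,J_3$. Let $n(x)$ be the number of intersections of the arc
$W=\{H_\tau x:\tau\in UJ_1\}$ with the part $\Sigma=\{\psi\in rJ_2,\ t\in\Delta J_3\}$ of the
transversal. Apply $G_{T_2}$. By~\eqref{e.T1}, $W$ becomes an arc of length $\asymp1/r$. The
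set $\Sigma$ becomes a rectangle with sides $\asymp1$ and $\asymp\Delta$, uniformly
transverse to $H$. After subdividing $J_2$ into a fixed number of parts, the rectangle is the
base of an embedded flow box of small fixed length, and a fixed bump in the flow direction
has nearly the same $m^s$-integral on all its plaques.

In~\eqref{e.equi} take for $\phi$ this bump times a Lipschitz approximation, from above or
from below, of the indicator of the rectangle. Then $\|\phi\|_{\rm Lip}=O(1/\Delta)$ and
$m(\phi)\asymp\Delta$. As $r^c/\Delta=o(\Delta)$, we find that $n(x)$ is asymptotic to
$m^s(W)$ times a number which does not depend on $x$. By unique ergodicity $m^s(W)/U$
converges uniformly to a positive constant. So $n(x)$ is uniformly asymptotic to its mean,
which by~\eqref{e.flux} is $(1+o(1))\frac\Delta r|J_1|\,\nu^r(J_2)\,|J_3|$.

This estimate shows that the crossings with $t_\gamma$ within $O(r)$ of $0$ or $\Delta$ are
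negligible. The expression in the lemma therefore equals
$$
\frac r\Delta\sum_{\gamma:\,0\le t_\gamma\le\Delta}\ \int f(\tau_\gamma/U,\psi_\gamma/r,t)\,dt+o(1),
$$
and the lemma follows on approximating the summand by step functions.
\end{proof}

To apply Theorem~\ref{t.core} we need a substitute for $(\tau_\gamma,\psi_\gamma)$ which
does not depend on the metric. Fix a finite symmetric generating set of $\Gamma$, with word
length $\|\cdot\|$, and a shortest word for each $\kappa\in\Gamma$. By the Morse lemma, the
images of $o$ under the prefixes of this word form a path which follows the geodesic
$[o,\kappa o]$ within a bounded distance, uniformly in $\theta$. In particular $|\cdot|$ is
additive along the word up to a bounded error.

Given $A,B\in\Gamma$ and an integer $K$, let $\cI(A,B)$ be the set of $\kappa$ with
$\|\kappa\|\ge\|A\|+\|B\|$ whose prefix $A'$ of length $\|A\|$ and suffix $B'$ of length
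$\|B\|$ satisfy $\|A^{-1}A'\|\le K$ and $\|B'B^{-1}\|\le K$. The \emph{colour} of $\kappa$ is
the pair $(A^{-1}A',B'B^{-1})$. A \emph{test} consists of $K$ and, for each colour, a
function in $\cF$ supported in $[-K,K]$. There are countably many tests.

A test and a triple $(z,A,B)$ define a function $\Phi$ by~\eqref{e.Phi}, where
$\cI=\cI(A,B)$, $\ell_\kappa=d(z,\kappa o)$, and $f_\kappa$ is the function of the colour of
$\kappa$. Call the triple \emph{$T$-exceptional} if $d_0(z,\Gamma o)\ge1/K$,
$\|A\|,\|B\|\le KT$, and $|\langle\Phi\rangle_I|>1/T$ for some grid interval $I$ within
distance $K$ of $|A|+|B|+T/h$.

\begin{lemma}\label{l.exc}
For almost every metric and every test,
$$
\sum_T\int_\Omega\ \sum_{A,B:\ (z,A,B)\ T\text{-exceptional}}e^{-h(|A|+|B|)}\,dz<\infty .
$$
\end{lemma}

\begin{proof}
Fix the test, $z$ and a large $T$. Take a cell of Theorem~\ref{t.core}, with $C_0$ large in
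terms of $K$. In the cell $h$, $|A|$ and $|B|$ vary by $O(T\eta)$, so up to bounded factors
we may evaluate the weights at $g_*$. Only those $\kappa\in\cI(A,B)$ contribute whose
$g_*$-length is within $K+2$ of $|A|+|B|+T/h$. Call this set $\cI'(A,B)$. The middle part of
the word of such a $\kappa$ has norm at most $T/h+C$, so $\#\cI'(A,B)\le Ce^T$
by~\eqref{e.count}. There are $O(T^2)$ grid intervals to consider. By Theorem~\ref{t.core}
and Markov's inequality, the triple is $T$-exceptional with conditional probability at most
$$
CT^3\big(T^{-12}+T^2e^{-T}\#(\cI'(A,B)\cap\cR)\big).
$$
The sum of all the weights is $O(T^2)$ by~\eqref{e.count}. Each $\kappa$ lies in $O(T^2)$ of
the sets $\cI'(A,B)$, and for these $e^{-h(|A|+|B|)-T}\le Ce^{-h\ell_\kappa}$. Finally
$\sum_{\kappa\in\cR}e^{-h\ell_\kappa}\le CT^{-11}$ by Theorem~\ref{t.rec}(i). So the inner
sum in the lemma has expectation $O(T^{-4})$, uniformly in $z$. The area forms of our metrics
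are comparable, and the lemma follows from Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.marked}]
Fix a metric as in Lemma~\ref{l.exc}. Put $R=C_1T$, where the constant $C_1$ is so large
that $R-T_1$ exceeds a large multiple of $T$. Let $\kappa_0=\kappa_0(x)$ be the element for
which the base point of $G_Rx$ lies in $\kappa_0\Omega$. Put $p=\kappa_0o$ and
$s_0=d(z',p)=R+O(1)$.

\medskip
\noindent(I) \emph{Typical pairs.}
By (H1), the ray $[z,\zeta)$ meets $A\Omega$ with $\nu_z$-measure at most $Ce^{-h|A|}$.
Likewise $\kappa_0(x)$ takes each value with $\mu$-measure at most $Ce^{-hR}$. At most
$Ce^{h(R-|B|)}$ of its values have the suffix $B$, so $B$ is a suffix of $\kappa_0(x)$ with
$\mu$-measure at most $Ce^{-h|B|}$. Lemma~\ref{l.exc} and the Borel--Cantelli lemma now give
the following for almost every $(x,y)$. For every test and all large $T$, no triple
$(z,A,B)$ for which $[z,\zeta)$ meets $A\Omega$ and $B$ is a suffix of $\kappa_0$ is
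$T$-exceptional. Fix such a pair, with $z\notin\Gamma o$.

\medskip
\noindent(II) \emph{The colour determines the first two coordinates.}
Let $f$ be supported in $[-D,D]^3$, let $0<\epsilon<1$, and let $n$ be a large integer.
Below, ``near'' means within a distance that does not depend on $n$ or $r$. Choose $A$ so that
the base point of $G_{T_2+n}y$ lies in $A\Omega$. Choose a suffix $B$ of $\kappa_0$ so that
$\kappa_0B^{-1}o$ is near the base point of $G_{T_1-n}x$. By~\eqref{e.T1},
\begin{equation}\label{e.level}
|A|+|B|+T/h=s_0+2n+O(1).
\end{equation}

Call $\gamma$ \emph{relevant} if $|t_\gamma|\le1$, $|\tau_\gamma|\le(D+1)U$ and
$|\psi_\gamma|\le(D+1)r$. Only relevant $\gamma$ contribute to $\Pi_f(G_{-s}x)$ for
$0\le s\le2/T$. For such $\gamma$ the ray $[z,\gamma\xi)$ is near the ray of $y$ at time
$T_2$. By (H2) it is near the ray of $\gamma x$ from time $T_1$ on, so it passes near
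$\gamma p=\kappa o$, where $\kappa=\gamma\kappa_0$. Compare the word of $\kappa$ with that of
$A$ from the left, and with that of $\kappa_0$ from the right. The Morse lemma shows that
$\kappa\in\cI(A,B)$, provided $K$ is large in terms of $n$. It also shows that the prefix and
suffix of $\kappa$ give points $A'o$ and $\kappa B'^{-1}o$ which are near $[z,\gamma\xi)$ at
a time at least $T_2+cn$, and at a time at most $T_1-cn$, respectively.

Let $\kappa'=\gamma'\kappa_0\in\cI(A,B)$ have the same colour as $\kappa$. We claim that if
$n$ is large, then
\begin{equation}\label{e.marks}
|\tau_{\gamma'}-\tau_\gamma|\le\epsilon U,\qquad
|\psi_{\gamma'}-\psi_\gamma|\le\epsilon r,\qquad
t_{\gamma'}=\ell_{\kappa'}-s_0+O(e^{-2T}).
\end{equation}
Indeed, the segment $[\gamma'^{-1}z,p]$ passes near $p_1=\kappa_0B'^{-1}o$, and the ray
$[\gamma^{-1}z,\xi)$ passes near $p_1$ and, much later, near $p$. Since triangles are thin,
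the ray $[\gamma'^{-1}z,\xi)$ also passes near $p_1$ and $p$.

The point $p_1$ lies at height at most $T_1-cn+O(1)$ above the horocycle of $x$. So (H2)
gives $|\tau_{\gamma'}-\tau_\gamma|\le Ce^{-cn}U$. Next, both $[z,\gamma\xi)$ and
$[z,\gamma'\xi)$ pass near $A'o$. At time $T_2$ they are therefore within $Ce^{-cn}$ of each
other, whence $|\psi_{\gamma'}-\psi_\gamma|\le Ce^{-cn}r$. Finally, seen from a point
$w\in[p,\xi)$, the points $\gamma'^{-1}z$ and $z'$ subtend an angle at most
$Ce^{-c(R-T_1+d(p,w))}$. This angle bounds the gradient of
$w\mapsto d(\gamma'^{-1}z,w)-d(z',w)$. That function equals $\ell_{\kappa'}-s_0$ at $p$ and
tends to $t_{\gamma'}$ as $w\to\xi$. Integration along the ray proves the last part
of~\eqref{e.marks}, by the choice of $C_1$.

\medskip
\noindent(III) \emph{Conclusion.}
Enlarge $K$ so that $K\ge3D+1$, $d_0(z,\Gamma o)\ge1/K$, $\|A\|,\|B\|\le KT$, and so that,
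by~\eqref{e.level}, $s_0$ is within $K-1$ of $|A|+|B|+T/h$. For each colour that contains
some $\gamma\kappa_0$ with $\gamma$ relevant, pick one such $\gamma$. Assign to the colour a
function in $\cF$, supported in $[-3D-1,3D+1]$, which is uniformly within $\epsilon$ of
$$
v\mapsto f\big(\tau_\gamma/U,\ \psi_\gamma/r,\ v/(re^T)\big).
$$
Assign zero to the other colours. As $1\le re^T\le e$, these functions can be taken from a
finite subset of $\cF$. So only finitely many tests occur as $r\to0$, and by (I) the triple
$(z,A,B)$ is not $T$-exceptional for small $r$. Up to a fraction $O(1/T)$, the interval
$[s_0,s_0+1/T]$ is a union of grid intervals. Hence
\begin{equation}\label{e.small}
T\int_0^{1/T}\Phi(s_0+s)\,ds\to0 .
\end{equation}

Put $F_\kappa=0$ for $\kappa\notin\cI(A,B)$. Let $f_1:\R^3\to[0,1]$ be continuous, compactly
supported and equal to one on $[-3D-3,3D+3]^3$. By~\eqref{e.marks}, for small $r$, all
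$\gamma$ and $0\le s\le2/T$,
$$
\big|f(X_\gamma(G_{-s}x))-F_{\gamma\kappa_0}(s_0+s)\big|\le\epsilon'f_1(X_\gamma(G_{-s}x)),
$$
where $\epsilon'\to0$ as $\epsilon\to0$. We apply Lemma~\ref{l.meso} to $f$ and $f_1$. It
shows that the average over $s\in[0,1/T]$ of the first product in $\Phi(s_0+s)$ is within
$O(\epsilon')$ of the average of $\Pi_f(G_{-s}x)$. It also shows that
$\sum_\kappa\bar F_\kappa(s_0+s)=\Lambda_r(f)+O(\epsilon')+o(1)$ for each such $s$. Since
$\epsilon$ is arbitrary, the theorem follows from~\eqref{e.exp} and~\eqref{e.small}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.horo}]
Take $y$ such that Theorem~\ref{t.marked} holds for almost every $x$. The measure
$(G_{-s})_*\mu$ has density $e^{O(s)}$ with respect to $\mu$. So
$(G_{-s})_*\mathbb{P}\to\mathbb{P}$ in total variation as $s\to0$, and integration over $x$
gives
$$
\int\Pi_f\,d\mathbb{P}-e^{-\Lambda_r(f)}\to0 .
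$$
Every sequence of radii tending to zero has a subsequence along which $\nu^r$ converges to a
Radon measure $\nu^0$ of full support. Along it, the generating functionals converge, so
$\{X_\gamma(x)\}$ converges to the Poisson process on $\R^3$ with intensity
$d\tau\,d\nu^0\,dt$.

The vector field of $H$ is $C^1$. The squared distance to $y$ is therefore strictly convex
along orbits close to $y$, so each passage near $y$ produces at most one entry to
$\cB_r(y)$. This entry occurs within time $O(r)$ of the crossing of the transversal. The flow
box coordinates are $C^1$, so the crossings that produce an entry fill a set between
$(1-o(1))r\mathcal{E}$ and $(1+o(1))r\mathcal{E}$, where $\mathcal{E}$ is a fixed ellipse in
the $(\psi,t)$-plane. For the measure $d\nu^0\,dt$ the ellipse has a positive mass $\lambda$,
and its boundary is null because it meets each line $\psi=\mathrm{const}$ at most twice. So
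the entry times divided by $U$ converge to a Poisson process of intensity $\lambda$. Also
$U\lambda_r\to\lambda$ by~\eqref{e.flux}. Thus $\{\lambda_r\tau_r^j\}$ has the asserted limit
along the subsequence, and hence as $r\to0$.
\end{proof}

\section{Poisson distributed lengths of closed geodesics}\label{s.closed}

\begin{proof}[Proof of Theorem~\ref{t.closed}]
We have $N'(s)=e^{hs}/2s$. For large $T$ let $S_T$ be the set of large $s$ with
$e^T\le N'(s)<e^{T+1}$. It is an interval of length about $1/h$, on which
$|hs-T|\le2\log T$.

Fix $f\in\cF$ and define $\Phi$ by~\eqref{e.Phi}, with $f_i=f$ for all closed geodesics. In
a cell of Theorem~\ref{t.core}, only the geodesics with $|h(g_*)\ell_i^*-T|\le3\log T$
contribute to $\Phi$ on $S_T$. By~\eqref{e.count} there are at most $CT^3e^T$ of them, and by
Theorem~\ref{t.rec}(i) at most $T^{-9}e^T$ lie in $\cR$. As $\theta$ ranges over the cell,
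$O(T^2)$ grid intervals meet $S_T$. So the probability that $|\langle\Phi\rangle_I|>1/T$ for
some grid interval $I\subset S_T$ is $O(T^3\cdot T^{-7})$. By the Borel--Cantelli lemma, for
almost every metric and every $f\in\cF$,
$$
\max_{I\subset S_T}|\langle\Phi\rangle_I|\to0\qquad(T\to\infty).
$$

Fix such a metric, satisfying~\eqref{e.pgt}. On a grid interval $I\subset S_T$ we have
$N'=(1+o(1))\beta e^T$ for a number $\beta=\beta_I\in[1,e]$. By~\eqref{e.pgt},
$\sum_i\bar F_i(s)=\beta\int f+o(1)$ on $I$. With~\eqref{e.exp} this gives, uniformly in $I$,
$$
\Big\langle\prod_j\big(1-f(e^T(\ell_j-s))\big)\Big\rangle_I=e^{-\beta\int f}+o(1).
$$
By~\eqref{e.pgt} again, the average over $s\in I$ of the number of lengths within $Ce^{-T}$
of $s$ is bounded. So the last formula extends by uniform approximation to all continuous
$f:\R\to[0,1]$ with compact support, uniformly on equicontinuous families with a common
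compact support. Apply it to $f(\beta\,\cdot)$. For the relevant $j$ we have
$e_j-N(s)=\beta e^T(\ell_j-s)+o(1)$, and therefore
$$
\Big\langle\prod_j\big(1-f(e_j-N(s))\big)\Big\rangle_I=e^{-\int f}+o(1).
$$
Up to a fraction $o(1)$, the interval $[0,X]$ is a union of intervals $N(I)$. Thus the
average of $\prod_j(1-f(e_j-t))$ over $t\in[0,X]$ tends to $e^{-\int f}$, which is the
convergence to the Poisson process.

In particular the probability that $(t,t+u]$ contains no $e_j$ tends to $e^{-u}$. Since
$e_n\sim n$, this says that
$$
\frac1n\sum_{j\le n}(e_{j+1}-e_j-u)_+\to e^{-u}\qquad(u>0).
$$
The left side is a convex function of $u$ and the limit is differentiable, so the right
derivatives converge. This is the statement about gaps.
\end{proof}

\end{document}
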